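\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\eps}{{\epsilon}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Int}{\operatorname{int}}

\title{Averaging Through the Bifurcation Diagram \\ for Fully Coupled
Deterministic \\ Fast-Slow Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

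\begin{abstract}
This paper concerns fully coupled fast-slow maps
\[
x_{n+1}=x_n+\eps a(x_n,\theta_n,y_n),\quad
\theta_{n+1}=d\theta_n\bmod1,\quad
y_{n+1}=p_n-y_n^2,
\]
where the parameter $p_n$ of the quadratic map is a coordinate of the slow
variable $x_n$. Under a drift condition and a nondegeneracy condition on $a$,
and for $d$ large, we prove averaging as $\eps\to0$, outside a set of initial
conditions of measure $e^{-c/\eps}$.

No parameters are excluded. The slow variable crosses periodic windows,
period-doubling cascades and stochastic parameters, and the averaged vector
field may be discontinuous on a set of positive measure. The variable $\theta$
acts on $y$ only through the slow variable. Without it, the conclusion is false.
\end{abstract}

\section{Introduction}

In its classical form, the method of averaging~\cite{SVM} applies to systems
\[
x_{n+1}=x_n+\eps a(x_n,y_n),\quad y_{n+1}=Ty_n,
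\]
where the fast map $T$ has an ergodic invariant probability measure $\nu$.
By the ergodic theorem and Gronwall's lemma, for $\nu$-almost every $y_0$ the
slow variable follows the ODE $\dot X=\int a(X,y)\,d\nu(y)$ over times of
order $1/\eps$.

The ergodic theorem is no longer available for a fully coupled system
\begin{align}\label{eq-full}
x_{n+1}=x_n+\eps a(x_n,y_n),\quad y_{n+1}=T_{x_n}y_n.
\end{align}
The expected limit is $\dot X=\bar a(X)$, with $\bar a(x)=\int a(x,y)\,d\nu_x(y)$
and $\nu_x$ the physical measure of $T_x$. For such systems and their continuous
time analogues, this was proved by Anosov~\cite{Anosov} when the measures $\nu_x$
have smooth densities, by Kifer~\cite{Kifer04,Kifer05,Kifer09} for expanding and
Axiom~A fast dynamics, and by Dolgopyat~\cite{Dolgopyat} for certain partially
hyperbolic fast dynamics. For expanding circle maps much finer results are
known~\cite{DL,DFF}. In all of these works $\bar a$ is continuous.
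Kifer~\cite{Kifer05} raised the prospect of treating nonuniformly hyperbolic fast
dynamics.

Korepanov, Kosloff \& Melbourne~\cite{KKM} reached nonuniformly expanding maps by
letting the fast map depend on $\eps$ but not on $x$. Their results include
quadratic maps, provided that the parameter stays in a Cantor set on which the
Collet-Eckmann condition holds with uniform constants. Dobbs \&
Korepanov~\cite{DK} showed that convergence can break down when the parameter is
unrestricted. In a fully coupled system no such restriction is possible, since the
slow variable sweeps out an interval.

The quadratic family $f_p(y)=p-y^2$ is the basic test of whether averaging
survives bifurcations of chaotic fast dynamics. By Lyubich~\cite{Lyubich}, almost
every $f_p$ has a physical measure $\nu_p$, so there is a candidate for the
averaged equation. There are two obstacles. First, periodic windows are dense,
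and $p\mapsto\nu_p$ is discontinuous on a set of positive measure, even after a
null set is discarded~\cite{Thunberg}. Second, each window contracts the fast
variable by a factor $e^{-c/\eps}$, and so erases the randomness of its initial
condition. The second obstacle is a real one: because of bifurcation
delay~\cite{Neishtadt,Baesens,FS}, averaging can fail for~\eqref{eq-full} with
$T_p=f_p$, even when $a$ is affine.

Here we show that one further fast degree of freedom is enough to restore
averaging across the whole bifurcation diagram. The fast map is the product
\[
(\theta,y)\mapsto(d\theta\bmod1,\;p-y^2),
\]
that is, a Viana map~\cite{Viana} with the coupling set to zero, and $p$ is a
slow variable driven by both $\theta$ and $y$. The system is deterministic and may
be polynomial. Our main result, Theorem~\ref{thm-main}, states that if $d$ is
large, $p$ drifts in a definite direction, and its velocity depends
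nondegenerately on $\theta$, then the slow motion follows the averaged equation
outside a set of measure $e^{-c/\eps}$. This is the bound that Kifer obtained in
the uniformly hyperbolic case. The dependence on $\theta$ may be arbitrarily weak.
As far as we know, this is the first averaging theorem for a deterministic fully
coupled system whose physical measures are discontinuous on a set of positive
measure.

The result is related to stochastic stability of quadratic maps~\cite{BV,Shen},
but those theorems need independent perturbations with a density. Our
perturbations depend on the orbit and have finite entropy, and they accumulate
into a drift much larger than a single step. The proof has two main ingredients.
The first is an estimate, valid at every parameter, for two orbits chosen
independently: the product of the secant slopes between them has subexponential
expectation. It replaces the volume lemma of hyperbolic theory, and rests on an
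$L^2$ bound for lacunary sums which we prove by adapting the transversality method
of Tsujii~\cite{Tsujii}. The second is an entropy argument that requires no bound
on the frequency of close returns to the critical point. After such a return the
orbit shadows the critical orbit, and by a theorem of Avila \& Moreira~\cite{AM2}
the critical orbit already has the right statistics. We also use admissible
curves~\cite{Viana}, bound periods~\cite{BC}, the entropy approach to large
deviations~\cite{Young}, and a splitting of empirical measures in the spirit
of~\cite{BCS,Burguet}.

\vspace{1ex}
The sections are arranged as follows. Section~\ref{sec-main} states
Theorem~\ref{thm-main} and discusses the averaged equation. The two-point estimate
is proved in Section~\ref{sec-two}. Section~\ref{sec-block} deduces large
deviation bounds near almost every parameter, and Section~\ref{sec-proof}
completes the proof of the theorem. Examples are given in Section~\ref{sec-eg}.
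Section~\ref{sec-counter} shows that the dependence on $\theta$ cannot be dropped.
Lacunary sums are treated in Appendix~\ref{sec-lac}.

\section{Averaging theorem for quadratic fast dynamics}
\label{sec-main}

For $p\in(0,2)$, the map $f_p(y)=p-y^2$ preserves the interval
$I_p=[-\beta_p,\beta_p]\subset(-2,2)$, where $\beta_p=\frac12(1+\sqrt{1+4p})$.
Invariant measures for $f_p$ are always taken on $I_p$. We identify $\T=\R/\Z$
with $[0,1)$. Points of $\R^m$, $m\ge1$, are written $x=(p,z)$, where $p=x^1$ is
the first coordinate. We study the system
\begin{align}\label{eq-sys}
x_{n+1}=x_n+\eps a(x_n,\theta_n,y_n),\quad
\theta_{n+1}=d\theta_n\bmod1,\quad
y_{n+1}=f_{p_n}(y_n),
\end{align}
where $d$ is an integer, $x_n=(p_n,z_n)$ and $p_0\in(0,2)$.
Set $\hat x_\eps(t)=x_{[t/\eps]}$.

\paragraph{Assumptions}
The function $a:\R^m\times\T\times[-2,2]\to\R^m$ is $C^2$, and is bounded together
with its first two derivatives. Let $K$ be a bound for $|\partial_\theta a^1|$ and
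$|\partial_\theta^2a^1|$, where $a^1$ is the first component of $a$. Let
$L\ge\max\{1,K\}$ bound $|a|$ and the Lipschitz constants of $a$ in each of
$x,\theta,y$. Write $b(x,y)=\int_\T a(x,\theta,y)\,d\theta$.

The \emph{drift condition} is that, for some $b_0>0$,
\begin{align}\label{eq-drift}
\int b^1(x,y)\,d\mu(y)\ge b_0
\end{align}
for all $x=(p,z)$ with $p\in(0,2)$ and all $f_p$-invariant probability measures
$\mu$. This holds for instance if $\inf b^1>0$. (The case where all these
integrals are at most $-b_0$ is identical, with the direction of the $p$-axis
reversed.) The \emph{nondegeneracy condition} is that, for some $\kappa>0$,
\begin{align}\label{eq-nondeg}
\Leb\{\theta\in\T:|\partial_\theta a^1(x,\theta,y)-v|\le\kappa\}\le\tfrac1{100}
\quad\text{for all $x$, $y$ and $v\in\R$.}
\end{align}
This forces $\kappa<K$. Finally, we require
\begin{align}\label{eq-d}
d\ge1000K/\kappa.
\end{align}

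\subsection{Typical parameters}

For a given $p$, let $c_j=f_p^j(0)$ and $\Lambda_j=\prod_{i=1}^j|2c_i|$, with
$\Lambda_0=1$.

\begin{defn}
A parameter $p\in(0,2)$ is \emph{typical} if one of the following holds.
\begin{itemize}
\item[(R)] $f_p$ has a hyperbolic attracting cycle. This cycle attracts $0$, and
we let $\nu_p$ be the invariant probability measure on it.
\item[(S)] $f_p$ has an absolutely continuous invariant probability measure
$\nu_p$, and there are $C,\lambda>0$ such that
\[
\Lambda_j\ge C^{-1}e^{\lambda j},\quad |c_j|\ge C^{-1}j^{-2}\quad(j\ge1),
\qquad \frac1n\sum_{j=0}^{n-1}\delta_{c_j}\to_w\nu_p .
\]
\end{itemize}
\end{defn}

We use the following theorem. The dichotomy is due to Lyubich~\cite{Lyubich}, the
two inequalities in~(S) are \cite[Theorems~A and~B]{AM1}, and equidistribution of
the critical orbit is proved in~\cite{AM2}.

\begin{thm}[Lyubich, Avila \& Moreira]\label{thm-typ}
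Almost every $p\in(0,2)$ is typical.
\end{thm}

Fix a Borel set $\mathcal G$ of typical parameters with full measure. On
$\mathcal G$, the measure $\nu_p$ is the limit of the averages along the critical
orbit, so it depends measurably on $p$. For $p\notin\mathcal G$, set
$\nu_p=\delta_{-\beta_p}$; this choice has no effect on the results.

\begin{prop}\label{prop-known}
Let $p$ be typical and let $\mu$ be an $f_p$-invariant probability measure giving
no mass to an attracting cycle. Then $\log|y|\in L^1(\mu)$. If the entropy
satisfies $h(\mu)\ge\int\log|2y|\,d\mu$, then (S) holds and $\mu=\nu_p$.
\end{prop}

\begin{proof}
The ergodic components of $\mu$ have positive Lyapunov exponent. In case~(R) this
is because $f_p$ is uniformly expanding off the basin of the
cycle~\cite[Chapter~III]{dMvS}. In case~(S) it follows from the Collet-Eckmann
condition~\cite{NS,BK}. Since $\log|2y|$ is bounded above, it is integrable.

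By Ruelle's inequality~\cite{Ruelle}, the hypothesis on $h(\mu)$ forces entropy
and exponent to be equal for almost every component. By Ledrappier's
theorem~\cite{Ledrappier}, these components are absolutely continuous. There is no
absolutely continuous invariant probability measure in case~(R), and only one in
case~(S)~\cite[Chapter~V]{dMvS}.
\end{proof}

\subsection{The averaged equation and the main theorem}

The averaged equation is
\begin{align}\label{eq-ODE}
\dot X=\bar a(X),\quad X(0)=x_0,\qquad\text{where}\quad
\bar a(p,z)=\int b(p,z,y)\,d\nu_p(y).
\end{align}
The field $\bar a$ is bounded, measurable in $p$, and Lipschitz in $z$, with
$\bar a^1\ge b_0$. A solution is a Lipschitz path satisfying~\eqref{eq-ODE} almost
everywhere. By Lemma~\ref{lem-ODE} below, there is a unique solution $X$, defined
up to the time $T_*$ at which $X^1$ reaches the end of $(0,2)$.

\begin{thm}\label{thm-main}
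Assume~\eqref{eq-drift}--\eqref{eq-d}. Let $0<T<T_*$ and let
$Y_0\subset\Int I_{p_0}$ be compact. For every $\gamma>0$, there exist
$c,\eps_0>0$ such that
\[
\Leb\Bigl\{\theta_0\in\T:\sup_{t\in[0,T]}|\hat x_\eps(t)-X(t)|>\gamma\Bigr\}
\le e^{-c/\eps}
\]
for all $\eps\in(0,\eps_0)$ and all $y_0\in Y_0$.
\end{thm}

Orbits for which $y_n$ leaves $[-2,2]$ before time $T/\eps$ are counted as part of
the exceptional set.

\begin{rmk}
The initial parameter $p_0$ need not be typical, and $y_0$ need not be random.
The theorem gives convergence in probability for every absolutely continuous
distribution of $(\theta_0,y_0)$ on $\T\times I_{p_0}$. By the Borel-Cantelli
lemma, it gives almost sure convergence along $\eps=1/n$.
\end{rmk}

\begin{rmk}
We have not tried to optimise~\eqref{eq-d}, but our proof does need $d$ to be
large. It gives no information on the dependence of $c$ on $\gamma$, and does not
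cover drifts that change sign.
\end{rmk}

\begin{lemma}\label{lem-ODE}
Equation~\eqref{eq-ODE} has a unique solution on a maximal interval $[0,T_*)$.
For each $T<T_*$ there is a constant $C$ such that
\[
\sup_{[0,\tau]}|Y-X|\le C\int_0^\tau|\dot Y-\bar a(Y)|\,dt
\]
for all $\tau\le T$ and all $L$-Lipschitz paths
$Y:[0,\tau]\to(0,2)\times\R^{m-1}$ with $Y(0)=x_0$.
\end{lemma}

\begin{proof}
We use $p$ as the independent variable. Denote $z$-components by a superscript
$z$, and let $\Phi=(\bar a^z,1)/\bar a^1$. This function is bounded, measurable in
$p$ and Lipschitz in $z$. By Carath\'eodory's theorem, there is a Lipschitz
solution $U(p)=(\zeta(p),s(p))$ on $(0,2)$ of $U'=\Phi(p,\zeta)$,
$U(p_0)=(z_0,0)$. The function $s$ is increasing and bi-Lipschitz, so
$X(s(p))=(p,\zeta(p))$ defines a solution of~\eqref{eq-ODE}, with $T_*=s(2-)$.

Given $Y$, let $e=|\dot Y-\bar a(Y)|$ and $V(t)=(Y^z(t),t)$. Then
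$|\dot V-\Phi(Y)\dot Y^1|\le Ce$. By change of variables,
\[
U(Y^1(t))=U(p_0)+\int_0^t\Phi\bigl(Y^1,\zeta(Y^1)\bigr)\dot Y^1 .
\]
Hence $E=V-U\circ Y^1$ satisfies $|E(t)|\le C\int_0^te+C\int_0^t|E|$, and
Gronwall's lemma gives $|E|\le C\int_0^\tau e$. Finally, $Y(t)$ is within $|E(t)|$
of $X(s(Y^1(t)))$, and $s(Y^1(t))$ is within $|E(t)|$ of $t$. Since $X$ is
Lipschitz, the estimate follows, and it implies uniqueness.
\end{proof}

\section{Admissible curves and a two-point estimate}
\label{sec-two}

From now on $\eps$ is small, and $C$ denotes constants that are independent of
$\eps$ and may change from one occurrence to the next. We use the scales
\[
\ell=\log(1/\eps),\qquad M=\lceil\ell^{1/4}\rceil,\qquad
N=\lceil\ell^2\rceil,\qquad \eta=3LN\eps.
\]
Note that $C^M=\eps^{-o(1)}$, $\;\eta=\eps^{1-o(1)}$, $\;\log N=o(M)$ and
$\ell=o(N)$.

\subsection{Admissible curves}

Choose compact intervals $P_0,P\subset(0,2)$ with $X^1([0,T])\subset\Int P_0$ and
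$P_0\subset\Int P$. For small $\varsigma>0$, the intervals
$J_p=[-\beta_p+\varsigma,\beta_p-\varsigma]$ satisfy $Y_0\subset J_{p_0}$ and
$f_p(J_p)\subset\Int J_p$ for all $p\in P$. Hence an orbit starting in
$\Omega=\{(x,y):p\in P,\ y\in J_p\}$ remains there as long as $p_n\in P$.

\begin{defn}
A $C^1$ curve $\theta\mapsto(x(\theta),y(\theta))$ from $[0,1)$ to $\Omega$ is
\emph{admissible} if
\[
|x'|\le L\eps,\qquad |p'|\le2K\eps/d,\qquad |y'|\le2K\eps/d.
\]
It is \emph{near} $p_*$ if $|p(\theta)-p_*|\le2LN\eps$ for all $\theta$.
\end{defn}

Given an admissible curve, we choose $\theta_0$ uniformly in $[0,1)$ and
start~\eqref{eq-sys} at the corresponding point of the curve. Probability and
expectation are denoted by $\PP$ and $\E$. Let $\cF_n$ be generated by the
intervals $[id^{-n},(i+1)d^{-n})$. On each of these atoms, $\theta_n$ is an affine
coordinate, uniformly distributed in $[0,1)$.

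\begin{lemma}\label{lem-adm}
On each atom of $\cF_n$ on which $p_1,\dots,p_n\in P$, the curve
$\theta_n\mapsto(x_n,y_n)$ is admissible. For $k\le n$, both $x_k$ and $y_k$ vary
by at most $L\eps$ on such an atom.
\end{lemma}

\begin{proof}
After one iterate, the three derivatives are bounded by
\[
\frac{2L\eps+O(\eps^2)}d,\qquad \frac{2K\eps/d+K\eps+O(\eps^2)}d,\qquad
\frac{(1+4)\,2K\eps/d}d .
\]
Since $d\ge1000$, the result follows by induction.
\end{proof}

If the curve is near $p_*\in P_0$, then $|p_k-p_*|\le\eta$ for $k\le N$. In
particular, Lemma~\ref{lem-adm} applies for $n\le N$.

\begin{lemma}\label{lem-theta}
For every $\gamma>0$ there exists $c>0$ such that, for small $\eps$ and every
admissible curve near a point of $P_0$,
\[
\PP\Bigl(\Bigl|\frac1N\sum_{k<N}\{a(x_k,\theta_k,y_k)-b(x_k,y_k)\}\Bigr|>\gamma\Bigr)
\le e^{-cN}.
\]
\end{lemma}

\begin{proof}
Choose $j$ with $Ld^{-j}\le\gamma/4$. In the $k$th summand, replace $(x_k,y_k)$ by
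its value at the left endpoint of the atom of $\cF_k$, and then take the
conditional expectation given $\cF_{k+j}$. This changes the summand by at most
$\gamma/4+O(\eps)$. The new summand is bounded by $2L$, is $\cF_{k+j}$-measurable,
and has mean zero given $\cF_k$. Now apply the Azuma-Hoeffding inequality to each
residue class of $k$ modulo~$j$.
\end{proof}

\subsection{The two-point estimate}

We need the following result, whose proof is in Appendix~\ref{sec-lac}.

\begin{lemma}\label{lem-lac}
Let $M\ge2$. Let $G_0,\dots,G_{M-2}\in\R$ with $G_{M-2}=1$, and suppose that
$g_k=\max_{j\ge k}|G_j|$ satisfies $g_{k-1}\le9g_k$ for $1\le k\le M-2$. Let
$A_k=a^1(\bar x,\cdot,\xi_k)$, where $\bar x\in\R^m$ and $\xi_k\in[-2,2]$. Let
$\psi:[0,1)\to\R$ be $C^1$ with $|\psi'|\le82Kg_0/d$, and set
\[
W(\theta)=\psi(\theta)+\sum_{k=0}^{M-2}G_kA_k(d^k\theta).
\]
Define $\tilde W$ in the same way from another such function $\tilde\psi$. If
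$\theta,\tilde\theta$ are independent and uniform in $[0,1)$, then
\[
\PP(|W(\theta)-\tilde W(\tilde\theta)|\le R)\le M^CR/g_0\quad\text{for all $R\ge1$,}
\]
where $C$ depends only on $K,\kappa,d$.
\end{lemma}

Define a weight $w$, which is a nondecreasing function of $|s|$, by
\[
w(s)=\begin{cases}|s|,&|s|\ge e^{-\sqrt\ell},\\
e^{-\ell^{1/3}}\max\{|s|,\eps\},&|s|<e^{-\sqrt\ell}.\end{cases}
\]

\begin{prop}\label{prop-two}
Take an admissible curve near a point of $P_0$, and let $(x_k,\theta_k,y_k)$ and
$(\tilde x_k,\tilde\theta_k,\tilde y_k)$ be two orbits started independently on
it. Then
\[
\E\prod_{k<n}w(y_k+\tilde y_k)\le e^{o(N)}\quad\text{as $\eps\to0$},
\]
uniformly in the curve and in $n\le N$.
\end{prop}

\begin{proof}
In this proof, $\cF_n$ denotes the product $\sigma$-algebra for the two orbits.
Let $D_k=y_k-\tilde y_k$, $\;\hat D_k=\max\{|D_k|,\eps\}$ and
$s_k=-(y_k+\tilde y_k)$. Then $|D_k|,|s_k|\le4$, and
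\begin{align}\label{eq-D}
D_{k+1}=s_kD_k+(p_k-\tilde p_k),\qquad |x_k-\tilde x_k|\le\eta.
\end{align}
For $n+M\le N$, define
\[
Z_n=\frac{\hat D_n}{\hat D_{n+M}}\prod_{k=n}^{n+M-1}w(s_k).
\]
We claim that there is an $\cF_{n+M}$-measurable $\hat Z_n\ge\max\{Z_n,1\}$ with
$\E(\hat Z_n\mid\cF_n)\le N^C$. Given the claim, multiply over consecutive
intervals of length $M$. The ratios telescope, $\hat D_k/\hat D_0\le4/\eps$, and
fewer than $M$ factors $w\le4$ are left over. Hence the expectation in the
proposition is at most $4^{M+1}\eps^{-1}N^{CN/M}=e^{o(N)}$.

\vspace{1ex}\noindent\emph{Step 1: small slopes.}
By~\eqref{eq-D},
\[
\max\{|s_k|,\eps\}\hat D_k\le\max\{|s_kD_k|,4\eps\}\le CN\hat D_{k+1}.
\]
So if $|s_k|<e^{-\sqrt\ell}$ for some $k\in[n,n+M)$, then
$Z_n\le e^{-\ell^{1/3}}(CN)^M\le1$. It therefore suffices to bound $Z_n$ on the
event
\[
\mathcal E=\{|s_k|\ge e^{-\sqrt\ell}\text{ for all }k\in[n,n+M)\}.
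\]
Let $\Pi_j=\prod_{k=n+j}^{n+M-1}|s_k|$ and $\Pi^*=\max_{0\le j\le M}\Pi_j$.
Iterating~\eqref{eq-D},
\begin{align}\label{eq-Pi}
\Pi_0|D_n|\le|D_{n+M}|+M\eta\Pi^*.
\end{align}
Also $\Pi_0\eps\le M\eta\Pi^*$, so
\begin{align}\label{eq-Z}
Z_n\le1+M\eta\Pi^*/\hat D_{n+M}\quad\text{on $\mathcal E$.}
\end{align}
We now fix an atom of $\cF_n$ and define $\hat Z_n$ on it.

\vspace{1ex}\noindent\emph{Step 2: separated orbits.}
Suppose that $|D_n|\ge\eps^{3/4}$ throughout the atom. On $\mathcal E$ we have
$\Pi_0\ge e^{-M\sqrt\ell}=\eps^{o(1)}$, while $M\eta\Pi^*\le\eps^{1-o(1)}$.
By~\eqref{eq-Pi}, $|D_{n+M}|\ge\eps^{3/4+o(1)}$, and by~\eqref{eq-Z} we may take
$\hat Z_n=2$.

\vspace{1ex}\noindent\emph{Step 3: close orbits.}
Otherwise, $|D_n|\le2\eps^{3/4}$ throughout the atom by Lemma~\ref{lem-adm}. Let
$(\bar x,\xi_0)$ be the value of $(x_n,y_n)$ at one point of the atom, let
$\bar p=\bar x^1$, and set $\xi_k=f_{\bar p}^k(\xi_0)$ and
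$A_k=a^1(\bar x,\cdot,\xi_k)$. The following calculation applies to both orbits.
For $k\le M$ we have $|x_{n+k}-\bar x|\le\eta$, so $u_k=y_{n+k}-\xi_k$ satisfies
$|u_{k+1}|\le4|u_k|+\eta$. Hence $|u_k|\le\eps^{3/4-o(1)}$. It follows that
\begin{align*}
u_{k+1}&=-2\xi_ku_k+(p_{n+k}-\bar p)-u_k^2\\
&=-2\xi_ku_k+(p_n-\bar p)+\eps\sum_{i<k}A_i(\theta_{n+i})+O(\eps^{3/2-o(1)}).
\end{align*}
Define
\[
H_k=\prod_{i=k}^{M-1}(-2\xi_i)\quad(0\le k\le M),\qquad
G_i=\sum_{k=i+2}^MH_k\quad(-1\le i\le M-1).
\]
Thus $H_M=G_{M-2}=1$ and $G_{M-1}=0$. Solving the recursion gives
$u_M=\eps W(\theta_n)+O(\eps^{3/2-o(1)})$, where $W$ has the form in
Lemma~\ref{lem-lac} with
\[
\eps\psi=H_0u_0+G_{-1}(p_n-\bar p),
\]
regarded as a function of $\theta_n$. The second orbit gives a sum $\tilde W$ with
the same $G_i$ and $A_i$. Therefore
\begin{align}\label{eq-DW}
|D_{n+M}-\eps(W(\theta_n)-\tilde W(\tilde\theta_n))|\le\eps.
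\end{align}

We check the hypotheses of Lemma~\ref{lem-lac}. For $0\le i\le M-2$ we have
$|H_{i+2}|=|G_i-G_{i+1}|\le2g_i$, and so
\[
|G_{i-1}|\le|G_i|+|H_{i+1}|\le g_i+4|H_{i+2}|\le9g_i .
\]
Hence $g_{i-1}\le9g_i$ for $i\ge1$, $\;|G_{-1}|\le9g_0$, and $|H_k|\le32g_0$ for
all $k$. By admissibility, $|\psi'|\le(32+9)\,2Kg_0/d$, as required.

On $\mathcal E$ we have $|s_{n+i}+2\xi_i|\le\eps^{3/4-o(1)}\le|s_{n+i}|/(2M)$.
Hence $\Pi_j\le2|H_j|$ and $\Pi^*\le64g_0$. Let $\underline D$ be the infimum of
$\hat D_{n+M}$ over each atom of $\cF_{n+M}$. By~\eqref{eq-Z}, we may take
\[
\hat Z_n=1+64M\eta g_0/\underline D.
\]
By Lemma~\ref{lem-adm} and~\eqref{eq-DW},
$\underline D\ge C^{-1}\eps\max\{1,|W-\tilde W|\}$. Given $\cF_n$, the variables
$\theta_n$ and $\tilde\theta_n$ are independent and uniform. Applying
Lemma~\ref{lem-lac} at the dyadic scales $R$ between $1$ and $2g_0$,
\[
\E\Bigl(\frac1{\max\{1,|W-\tilde W|\}}\Bigm|\cF_n\Bigr)
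\le\frac{M^C(1+\log g_0)}{g_0}.
\]
Since $g_0\le M4^M$ and $\eta=3LN\eps$, we obtain $\E(\hat Z_n\mid\cF_n)\le N^C$.
This proves the claim.
\end{proof}

\section{Large deviations near a typical parameter}
\label{sec-block}

Throughout this section $p_*\in P_0$ is typical, $f=f_{p_*}$ and $\nu=\nu_{p_*}$.
Constants may depend on $p_*$. For signed measures on $[-2,2]$, let
\[
\|\mu\|=\sup\Bigl\{\int\phi\,d\mu:|\phi|_\infty\le1,\ \Lip\phi\le1\Bigr\}.
\]
On positive measures, this norm metrises weak convergence.

\begin{thm}\label{thm-block}
For every $\gamma>0$ there exists $c>0$ such that, for small $\eps$ and every
admissible curve near $p_*$,
\[
\PP\Bigl(\Bigl\|\frac1N\sum_{k<N}\delta_{y_k}-\nu\Bigr\|>\gamma\Bigr)\le e^{-cN}.
\]
\end{thm}

\subsection{Bound periods}

A \emph{pseudo-orbit} is a sequence $y_0,\dots,y_{N-1}$ in $[-2,2]$ with
$|y_{k+1}-f(y_k)|\le\eta$. Orbits starting on a curve near $p_*$ are
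pseudo-orbits. We regard $0$ as having positive sign.

\begin{lemma}\label{lem-bound}
For every $\sigma>0$ there exists $r>0$ such that the following holds for small
$\eps$. To each pseudo-orbit we can assign, measurably, at most $\sigma N$
disjoint intervals in $\{0,\dots,N-1\}$, called \emph{bound periods}, with the
properties below. Times outside these intervals are called \emph{free}.
\begin{itemize}
\item[(a)] If $k$ is free, then $|y_k|\ge r$. In case (R), also $y_k\notin U$,
where $U$ is a fixed open neighbourhood of the attracting cycle.
\item[(b)] $\bigl\|\sum_{k\ \mathrm{bound}}(\delta_{y_k}-\nu)\bigr\|\le\sigma N$.
\item[(c)] Suppose that two pseudo-orbits $(y_k)$, $(\tilde y_k)$ have the same
bound periods, and the same sign at the first time of each. Then
$\prod w(y_k+\tilde y_k)\ge e^{-\sigma N}$, where the product is over the bound
times that precede the last free time.
\end{itemize}
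\end{lemma}

\begin{proof}
\emph{Case (R).} Choose an open set $U$ containing $0$ and the cycle, such that
$\overline U$ is a compact subset of the basin and $f(\overline U)\subset U$. (A
high preimage of a small trapping neighbourhood of the cycle will do.) There is at
most one bound period, which runs from the first visit to $U$ until time $N-1$.
Then (a) is clear and the product in (c) is empty. For small $\eta$, pseudo-orbits
cannot leave $U$. Since $\nu$ is the only invariant probability measure on
$\overline U$, by compactness there is $q_0$ such that, for small $\eta$, every
segment in $U$ of length at least $q_0$ has empirical measure within $\sigma$ of
$\nu$. A shorter segment contributes at most $2q_0\le\sigma N$. This proves~(b).

\vspace{1ex}\noindent
\emph{Case (S).} Let $C_0=2\sum_{j\ge0}\Lambda_j^{-1}$. Choose $\kappa_0\in(0,1)$
so small that the numbers $t_j=C_0\kappa_0j^{-4}/|c_j|$ satisfy
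$\sum_{j\ge1}t_j\le\frac14$. Let $r\le\frac12$ be small. Reading from left to
right, a bound period begins at each time $k$ with $|y_k|<r$ that does not lie in
an earlier period. Set $\Delta=y_k^2+\eta$, and let $q$ be the largest integer
such that
\[
\Lambda_{j-1}\Delta\le\kappa_0j^{-4}\quad\text{for all $1\le j\le q$.}
\]
The period is $\{k,\dots,k+q\}$, truncated at $N-1$ if necessary. Then (a) holds.
By maximality of $q$,
\begin{align}\label{eq-q}
\Lambda_q\Delta>\kappa_0(q+1)^{-4}.
\end{align}
Since $C^{-1}e^{\lambda j}\le\Lambda_j\le4^j$ and $\Delta\ge\eps$, it follows that
\begin{align}\label{eq-qsize}
C^{-1}\log(1/\Delta)\le q\le C\ell.
\end{align}
In particular, $q$ is as large as we wish when $r$ and $\eps$ are small, so there
are at most $\sigma N$ periods.

Consider an untruncated period, and let $e_j=|y_{k+j}-c_j|$. We claim that
\begin{align}\label{eq-shadow}
e_j\le C_0\Lambda_{j-1}\Delta\le t_j|c_j|\quad\text{for $1\le j\le q$.}
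\end{align}
The second inequality is the definition of $q$. For the first, note that
$e_1\le\Delta$ and $e_{j+1}\le(2|c_j|+e_j)e_j+\eta$. If~\eqref{eq-shadow} holds up
to $j$, then
\[
\frac{e_{j+1}}{\Lambda_j\Delta}
\le\Bigl(1+\frac{t_j}2\Bigr)\frac{e_j}{\Lambda_{j-1}\Delta}+\frac1{\Lambda_j}
\le\prod_{i\le j}\Bigl(1+\frac{t_i}2\Bigr)\sum_{i=0}^j\frac1{\Lambda_i}\le C_0,
\]
which proves the claim.

Thus $\sum_{j=0}^qe_j\le1$. Since the critical orbit equidistributes, the period
contributes $o(q)$ to the norm in (b), and this is at most $\sigma q/2$ when $r$
and $\eps$ are small. A truncated period contributes $O(\ell)=o(N)$. This
proves~(b).

For (c), consider a period preceding the last free time. It is untruncated, so
both pseudo-orbits satisfy~\eqref{eq-shadow} with the same $q$. For $1\le j\le q$,
\[
|y_{k+j}+\tilde y_{k+j}|\ge2|c_j|(1-t_j)\ge C^{-1}\ell^{-2}\ge e^{-\sqrt\ell}.
\]
At time $k$ the signs agree, so $w(y_k+\tilde y_k)\ge w(y_k)$. Using~\eqref{eq-q},
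the product over the period is at least
\[
w(y_k)\,\frac{\Lambda_q}2\ge\frac{\kappa_0}{2(q+1)^4}\,\frac{w(y_k)}\Delta .
\]
If $|y_k|\ge e^{-\sqrt\ell}$, then $\eta\le y_k^2$ and
$w(y_k)/\Delta\ge1/(2|y_k|)\ge1$. Otherwise,
\[
\frac{w(y_k)}\Delta=e^{-\ell^{1/3}}\frac{\max\{|y_k|,\eps\}}{y_k^2+\eta}
\ge e^{-\ell^{1/3}}\frac\eps{2\eta}=e^{-o(\sqrt\ell)},
\]
while $q\ge C^{-1}\sqrt\ell$ by~\eqref{eq-qsize}. In both cases the product over
the period is at least $e^{-\sigma q}$ when $r$ and $\eps$ are small. Multiplying
over the periods gives~(c).
\end{proof}

\subsection{Proof of Theorem~\ref{thm-block}}

The test functions defining $\|\cdot\|$ form a compact set in the uniform norm. So
it suffices, for each Lipschitz $\phi$ and each $\gamma>0$, to obtain an
exponential bound for the event
\[
B=\Bigl\{\frac1N\sum_{k<N}\phi(y_k)\ge\int\phi\,d\nu+\gamma\Bigr\}.
\]
Suppose that there is no such bound. Then there are a sequence $\eps\to0$ and
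admissible curves near $p_*$ for which $\PP(B)=e^{-o(N)}$. Write $\PP_B$ and
$\E_B$ for probability and expectation conditional on $B$.

\vspace{1ex}\noindent\emph{Step 1: limit measures.}
Apply Lemma~\ref{lem-bound} for each $\sigma\in\{1,\frac12,\frac13,\dots\}$.
Passing to a diagonal subsequence of $\eps$, we may suppose that
\[
\E_B\frac1N\sum_{k<N}\delta_{y_k}\to_w\mu,\qquad
\E_B\frac1N\sum_{k\ \mathrm{free}}\delta_{y_k}\to_w\mu_\sigma
\quad\text{for each $\sigma$.}
\]
Along a subsequence of $\sigma$, we have $\mu_\sigma\to_w\mu_0$ as $\sigma\to0$.
Let $\alpha$ be the mass of $\mu_0$. The measure $\mu$ is $f$-invariant, and
$\mu\ne\nu$ by the definition of $B$. By Lemma~\ref{lem-bound}(b),
\[
\mu=\mu_0+(1-\alpha)\nu.
\]
Hence $\alpha>0$, and $\bar\mu=\mu_0/\alpha$ is an invariant probability measure
different from~$\nu$.

Let $\mu^\sharp$ be obtained from $\mu$ by removing the mass on the attracting
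cycle, if there is one. By Lemma~\ref{lem-bound}(a), $\mu_\sigma\le\mu^\sharp$ for
all $\sigma$, and so $\mu_0\le\mu^\sharp$. By Proposition~\ref{prop-known},
$\log|y|\in L^1(\mu^\sharp)$. We will show that
\begin{align}\label{eq-goal}
h(\bar\mu)\ge\int\log|2y|\,d\bar\mu,
\end{align}
which contradicts Proposition~\ref{prop-known}.

\vspace{1ex}\noindent\emph{Step 2: a lower bound for entropy.}
Fix $\rho>0$. Let $\cP$ be a finite partition of $[-2,2]$ into intervals of length
at most $\rho$, whose endpoints are $\mu^\sharp$-null and include $0$. For given
$\sigma$, define the \emph{code} $\omega=(\omega_0,\dots,\omega_{N-1})$ of an
orbit as follows. If $k$ is free, $\omega_k$ is the element of $\cP$ containing
$y_k$. If $k$ is the first time of a bound period, $\omega_k$ is the sign of
$y_k$. Otherwise $\omega_k=*$. The alphabet $\mathcal A=\cP\cup\{+,-,*\}$ does not
depend on $\sigma$ or $\eps$.

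If $y,\tilde y$ lie in the same element of $\cP$, then
$|y+\tilde y|\ge\chi(y)$, where $\chi(y)=\max\{|y|,2|y|-\rho\}$. Let
\[
F=e^{-\sigma N}\prod_{k\ \mathrm{free}}\chi(y_k).
\]
Suppose that two orbits have the same code, and let $n-1$ be their last free time
(with $n=0$ if there is none). By Lemma~\ref{lem-bound}(a) and~(c), for small
$\eps$,
\[
F\le\prod_{k<n}w(y_k+\tilde y_k).
\]
Write $\PP[\omega]$ for the probability that an independent orbit has code
$\omega$, and define $\PP_B[\omega]$ similarly. Summing
Proposition~\ref{prop-two} over $n\le N$, we obtain
$\E(F\,\PP[\omega])\le e^{o(N)}$. On the other hand,
\[
\E(F\,\PP[\omega])\ge\PP(B)^2\,\E_B(F\,\PP_B[\omega]).
\]
Let $H_B(\omega)=-\E_B\log\PP_B[\omega]$ be the entropy of the code. Jensen's
inequality gives $H_B(\omega)\ge\E_B\log F-o(N)$. Since $\log\chi$ is continuous
on $\{|y|\ge r\}$,
\begin{align}\label{eq-lower}
\liminf_{\eps\to0}\frac1NH_B(\omega)\ge\int\log\chi\,d\mu_\sigma-\sigma.
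\end{align}

\vspace{1ex}\noindent\emph{Step 3: an upper bound for entropy.}
Fix $n\ge1$. Let $\pi_{\eps,\sigma}$ be the distribution under $\PP_B$ of the word
$(\omega_k,\dots,\omega_{k+n-1})$, where $k$ is chosen uniformly in
$\{0,\dots,N-n\}$. Cut the code into words of length $n$ in each of the $n$
possible ways, and use subadditivity and concavity of entropy. This gives
\begin{align}\label{eq-upper}
H_B(\omega)\le\frac NnH(\pi_{\eps,\sigma})+2n\log\#\mathcal A.
\end{align}
Passing to further subsequences, suppose that $\pi_{\eps,\sigma}\to\pi$ as first
$\eps\to0$ and then $\sigma\to0$.

If a word $v\in\cP^n$ occurs at time $k$, then $k$ is free and the distance from
$y_k$ to the closed set $\bigcap_{i<n}f^{-i}\overline{v_i}$ tends to zero with
$\eps$. Since $\mu_0$ is invariant and gives no mass to the endpoints of $\cP$, it
follows that $\pi(v)\le\mu_0(\bigcap_{i<n}f^{-i}v_i)$. The word $*\cdots*$ occurs
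only at bound times, so $\pi(*\cdots*)\le1-\alpha$. Any other word must cover the
first or last time of a bound period. There are at most $2n\sigma N$ such
positions, so these words have $\pi$-measure zero. As $\pi$ has mass $1$, all of
the inequalities are equalities. Hence
\[
H(\pi)\le\log2+\alpha H_{\bar\mu}\Bigl(\bigvee_{i<n}f^{-i}\cP\Bigr).
\]

\vspace{1ex}\noindent\emph{Step 4: conclusion.}
We have $|y|\le\chi(y)\le2|y|$, so $\log\chi\in L^1(\mu^\sharp)$. Since
$\mu_\sigma\le\mu^\sharp$, weak convergence implies that
$\int\log\chi\,d\mu_\sigma\to\int\log\chi\,d\mu_0$. Combining~\eqref{eq-lower}
and~\eqref{eq-upper},
\[
\alpha\int\log\chi\,d\bar\mu\le\frac{\log2}n
+\frac\alpha nH_{\bar\mu}\Bigl(\bigvee_{i<n}f^{-i}\cP\Bigr).
\]
Letting $n\to\infty$ gives $\int\log\chi\,d\bar\mu\le h(\bar\mu)$. Letting
$\rho\to0$ gives~\eqref{eq-goal} by dominated convergence. \qed

\section{Proof of Theorem~\ref{thm-main}}
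\label{sec-proof}

Let $\gamma>0$ be small. In this section, $C$ does not depend on $\gamma$, so it
suffices to prove the theorem with $C\gamma$ in place of $\gamma$.

\paragraph{A uniform set of parameters}
By Theorem~\ref{thm-typ} and Lusin's theorem, there is a compact set
$\cK\subset P_0\cap\mathcal G$ with $\Leb(P_0\setminus\cK)\le\gamma$ on which
$p\mapsto\nu_p$ is continuous. Let $\cK_j$ be the set of $p_*\in\cK$ for which
Theorem~\ref{thm-block} holds, for our $\gamma$, with $c=1/j$ and all $\eps<1/j$.
The sets $\cK_j$ increase to $\cK$, and hence so do their closures. Fix $j$ such
that $\cK'=\overline{\cK_j}$ satisfies $\Leb(P_0\setminus\cK')\le2\gamma$.

\paragraph{Bad blocks are rare}
The initial curve $\theta\mapsto(x_0,y_0)$ is constant, and so admissible. Divide
time into blocks $[iN,(i+1)N)$, where $0\le i<I=\lceil T/(N\eps)\rceil$. Call
block $i$ \emph{active} if, for every $i'\le i$, the function $p_{i'N}$ takes a
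value in $P_0$ on the atom of $\cF_{i'N}$ containing $\theta_0$. This event lies in
$\cF_{iN}$. By Lemma~\ref{lem-adm} and induction, an active block starts on an
admissible curve near a point of $P_0$. If this curve is near some point of
$\cK_j$, choose one such point $p_*$ for the atom.

Let $\mathbf e_i=N^{-1}\sum_k\delta_{y_k}$, with the sum taken over block $i$. An
active block is \emph{bad} if, somewhere on the atom of $\cF_{(i+1)N}$ containing
$\theta_0$, either
\[
\Bigl|\frac1N\sum_k\{a(x_k,\theta_k,y_k)-b(x_k,y_k)\}\Bigr|>2\gamma,
\]
or $p_*$ has been chosen and $\|\mathbf e_i-\nu_{p_*}\|>2\gamma$. The other active
blocks are \emph{good}. The event that block $i$ is bad lies in $\cF_{(i+1)N}$.
Both quantities above vary by $O(1/N)$ on atoms of $\cF_{(i+1)N}$. So
Lemma~\ref{lem-theta} and Theorem~\ref{thm-block} give
\[
\PP(\text{block $i$ is bad}\mid\cF_{iN})\le2e^{-c_1N}
\]
for some $c_1>0$. The probability of at least $\gamma I$ bad blocks is therefore at
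most
\[
2^I(2e^{-c_1N})^{\gamma I}\le e^{-c_1\gamma T/(2\eps)}
\]
for small $\eps$, uniformly in $y_0\in Y_0$.

\paragraph{Comparison with the averaged equation}
Fix $\theta_0$ with fewer than $\gamma I$ bad blocks. Let $Y$ be the piecewise
linear path with $Y(iN\eps)=x_{iN}$. Let $\tau$ be the smaller of $T$ and the time
$iN\eps$ at which the first inactive block begins. On $[0,\tau]$, the path $Y$ is
$L$-Lipschitz and $Y^1$ stays within $2LN\eps$ of $P_0$.

If $t\le\tau$ lies in the time interval of a good block $i$, then
\begin{align}\label{eq-Ydot}
\Bigl|\dot Y(t)-\int b(Y(t),y)\,d\mathbf e_i(y)\Bigr|\le3\gamma.
\end{align}
The points $Y(t)$ lie in a fixed compact set. If $\eps\to0$ and $Y(t)\to(p,z)$,
then every weak limit of the corresponding measures $\mathbf e_i$ is
$f_p$-invariant. By~\eqref{eq-drift} and compactness, the first component of the
integral in~\eqref{eq-Ydot} is at least $b_0-o(1)$. Hence $\dot Y^1\ge b_0/2$ on
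good blocks.

Suppose in addition that $Y^1(t)\in\cK'$. Then the block starts on a curve near a
point of $\cK_j$, so $p_*$ has been chosen, and $|p_*-Y^1(t)|\le\eta$. By uniform
continuity on $\cK$, we have $\|\mathbf e_i-\nu_{Y^1(t)}\|\le3\gamma$ for small
$\eps$. Together with~\eqref{eq-Ydot}, this gives
\[
|\dot Y(t)-\bar a(Y(t))|\le C\gamma.
\]

It remains to bound the measure of the other times. Bad blocks take up time at
most $2\gamma T$. Let $O$ be the set of parameters that are within $2LN\eps$ of
$P_0$ but not in $\cK'$. By change of variables,
\[
\int_0^\tau1_O(Y^1)\dot Y^1\,dt\le\Leb(O)\le3\gamma.
\]
Bad blocks contribute at least $-2\gamma TL$ to this integral, and
$\dot Y^1\ge b_0/2$ on good blocks. So the times in good blocks with $Y^1\in O$
have measure at most $C\gamma$.

Altogether, $\int_0^\tau|\dot Y-\bar a(Y)|\,dt\le C\gamma$, and
Lemma~\ref{lem-ODE} gives $|Y-X|\le C\gamma$ on $[0,\tau]$. For small $\gamma$,
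this implies that $Y^1(\tau)\in P_0$, so no inactive block can begin at time
$\tau$. Hence $\tau=T$. Since $|\hat x_\eps-Y|\le2LN\eps$, the proof is complete.
\qed

\section{Examples}
\label{sec-eg}

\begin{eg}[A single Fourier mode]\label{eg-cos}
Suppose that $a^1=v(x,y)+\alpha\cos2\pi\theta$, where $\inf v>0$ and $\alpha\ne0$.
Then~\eqref{eq-drift} holds, and~\eqref{eq-nondeg} holds with
$\kappa=|\alpha|/1000$, while $K=4\pi^2|\alpha|$. So Theorem~\ref{thm-main}
applies for all $d$ larger than an absolute constant, however small $\alpha$ is.

The substitution $u=\cos2\pi\theta$ turns $\theta\mapsto d\theta$ into the
Chebyshev polynomial $\mathsf T_d$. For instance, the polynomial map
\[
(p,u,y)\mapsto\bigl(p+\eps(1+y^2+\alpha u),\ \mathsf T_d(u),\ p-y^2\bigr)
\]
has the averaged equation $\dot p=1+\int y^2\,d\nu_p(y)$.
\end{eg}

\begin{eg}[Time averages along a sweep]\label{eg-sweep}
Take $m=2$ and $a=(1+\alpha\cos2\pi\theta,\,\phi(y))$, with $\alpha$ and $d$ as in
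Example~\ref{eg-cos} and $\phi\in C^2$. For $0<p_0<p_0+T<2$ and every
$y_0\in\Int I_{p_0}$, Theorem~\ref{thm-main} gives
\[
\eps\sum_{n<T/\eps}\phi(y_n)\to\int_{p_0}^{p_0+T}\!\!\int\phi\,d\nu_p\,dp
\]
in probability. By approximation, this holds for all continuous $\phi$. Thus the
points $(p_n,y_n)$ of a single orbit equidistribute on the bifurcation diagram
according to the measure $d\nu_p(y)\,dp$.

If $0\le\theta_0\le d^{-T/\eps-1}$, then $\cos2\pi\theta_n\ge\frac12$ for all
$n\le T/\eps$, and $p_n$ moves at the wrong speed. So the form $e^{-c/\eps}$ of the
bound in Theorem~\ref{thm-main} cannot be improved.
\end{eg}

\begin{eg}[Analytic couplings]
Suppose that $a$ is periodic in $x$, and that $a^1(x,\cdot,y)$ is real analytic and
nonconstant for every $(x,y)$. The functions $\partial_\theta a^1(x,\cdot,y)$ form
a compact subset of $C^0(\T)$, and each has finite level sets. By compactness,
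\eqref{eq-nondeg} holds for small $\kappa$. Hence, under the drift condition,
averaging holds for all sufficiently large $d$.
\end{eg}

\section{Counterexample without the expanding variable}
\label{sec-counter}

Set $\alpha=0$ and $\phi(y)=y$ in Example~\ref{eg-sweep}, so that
\[
p_{n+1}=p_n+\eps,\qquad z_{n+1}=z_n+\eps y_n,\qquad y_{n+1}=p_n-y_n^2.
\]
Take $(p_0,z_0)=(\frac23,0)$. The drift condition holds, but~\eqref{eq-nondeg}
does not. The next result is an instance of the known delay of
period-doubling~\cite{Baesens,FS}. We include a proof, based on the iteration of
Neishtadt~\cite{Neishtadt}.

\begin{prop}
There exists $T<T_*$ such that, for every $y_0\in\Int I_{p_0}$, the limit of
$z_{[T/\eps]}$ as $\eps\to0$ exists and differs from $X^2(T)$.
\end{prop}

\begin{proof}
The fixed point $\xi(p)=\frac12(\sqrt{1+4p}-1)$ is holomorphic on
$|p-\frac34|\le\frac12$, with $|\xi'|\le1$ there. Write
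$\nabla h(p)=h(p+\eps)-h(p)$, and let $B_k$ be the disc
$|p-\frac34|\le\frac14-8k\eps$. For $h$ holomorphic on $B_k$, Cauchy's estimate
gives $\sup_{B_{k+1}}|\nabla h|\le\frac17\sup_{B_k}|h|$. Define $\varphi_0=\xi$
and $\varphi_{k+1}(p)=\xi(p-\nabla\varphi_k(p))$. By induction,
$|\nabla\varphi_k|\le2\eps$ and $|\varphi_{k+1}-\varphi_k|\le7^{-k}\eps$ on
$B_{k+1}$. Since $\xi(p)+\xi(p)^2=p$,
\[
\varphi_k(p+\eps)-f_p(\varphi_k(p))=\nabla(\varphi_k-\varphi_{k-1})(p).
\]
Take $k=[1/(64\eps)]-1$ and $\varphi=\varphi_k$. On $[\frac58,\frac78]$ we obtain
\[
|\varphi-\xi|\le2\eps,\qquad
|\varphi(p+\eps)-f_p(\varphi(p))|\le e^{-1/(64\eps)}.
\]
Hence $e_n=|y_n-\varphi(p_n)|$ satisfies
\[
e_{n+1}\le(2\xi(p_n)+4\eps+e_n)e_n+e^{-1/(64\eps)}.
\]

Under $f_{2/3}$, every point of $\Int I_{2/3}$ converges to $\xi(\frac23)$. So
$e_n<0.01$ after a time that is bounded independently of $\eps$. For $p\le0.7$ we
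have $2\xi(p)<0.95$. Hence $e_n$ contracts geometrically, and
$e_n\le e^{-c/\eps}$ when $p_n$ reaches $0.7$, for some absolute constant
$c\in(0,\frac1{64})$. Let $s=c/4$. For $p\le\frac34+s$ we have $2\xi(p)\le1+s$. By
induction, $e_n\le2\eps^{-1}e^{(2s-c)/\eps}$ until $p_n$ reaches $\frac34+s$. With
$T=\frac1{12}+s$, it follows that
\[
z_{[T/\eps]}\to\int_{2/3}^{3/4+s}\xi(p)\,dp.
\]
For $p<\frac34$, the mean of $\nu_p$ is $\xi(p)$. For $\frac34<p<\frac54$, the
measure $\nu_p$ is carried by a $2$-cycle whose points sum to $1$, so its mean is
$\frac12<\xi(p)$. Hence the limit is strictly larger than $X^2(T)$.
\end{proof}

\begin{rmk}
This example relies on a cycle losing its stability as $p$ increases. We do not
know whether averaging holds without the variable $\theta$ when $p$ decreases.
\end{rmk}

\appendix

\section{Proof of the estimate for lacunary sums}
\label{sec-lac}

This appendix contains the proof of Lemma~\ref{lem-lac}. The inequality in
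Proposition~\ref{prop-rec} is modelled on that of Tsujii~\cite{Tsujii}, which has
also been applied to Weierstrass functions~\cite{BBR}. Here the coefficients $G_k$
need not be geometric, and we need a bound for the whole sum, with $\psi$ given.
This is obtained by a doubling argument, at the cost of the factor $M^C$.

For $r>0$, let $k_r(u)=r^{-2}\max\{r-|u|,0\}$, so that $\int k_r=1$. For
probability measures $\mu,\mu'$ on $\R$, define
\[
\langle\mu,\mu'\rangle_r=\iint k_r(u-u')\,d\mu(u)\,d\mu'(u')
=\frac1{r^2}\int\mu([t,t+r])\,\mu'([t,t+r])\,dt.
\]
This is an inner product, and the norm $\|\cdot\|_r$ is invariant under
translation. We have $\sum_{i\in\Z}rk_r(u-ir)=1$. If $R\ge r$, then at most $5R/r$
of these terms are nonzero somewhere on $[-R,R]$. By the Cauchy-Schwarz
inequality,
\begin{align}\label{eq-CS}
(\mu\times\mu')\{|u-u'|\le R\}\le5R\,\|\mu\|_r\|\mu'\|_r\quad\text{for $R\ge r$.}
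\end{align}

For $0\le j\le M-1$, an integer $0\le\omega<d^j$, and $\theta\in[0,1)$, let
\[
S_j^\omega(\theta)=\psi(t)+\sum_{k<j}G_kA_k(d^kt),\quad\text{where }
t=\frac{\omega+\theta}{d^j}.
\]
Define
\[
\mu_j^\theta=d^{-j}\sum_\omega\delta_{S_j^\omega(\theta)},\qquad
Q_j(r)=\int_0^1\|\mu_j^\theta\|_r^2\,d\theta.
\]
Then $Q_0(r)=1/r$, and the law of $W$ is $\int_0^1\mu_{M-1}^\theta\,d\theta$. Write
$\theta^i=(\theta+i)/d$ for $0\le i<d$. Let $\mu_{j,i}^\theta$ be the translate of
$\mu_j^{\theta^i}$ by $G_jA_j(\theta^i)$. Then
$\mu_{j+1}^\theta=d^{-1}\sum_i\mu_{j,i}^\theta$, and
\begin{align}\label{eq-avg}
\frac1d\sum_i\int_0^1\|\mu_{j,i}^\theta\|_r^2\,d\theta=Q_j(r).
\end{align}
By convexity, $Q_{j+1}(r)\le Q_j(r)$. Call $j\le M-2$ a \emph{record} if
$|G_j|=g_j$.

\begin{prop}\label{prop-rec}
There is a constant $C_1$, depending only on $K,\kappa,d$, such that
\[
Q_{j+1}(r)\le\tfrac1{100}Q_j(r)+C_1Q_j(g_j)
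\]
for every record $j$ and all $r\le g_j$.
\end{prop}

\begin{proof}
Since $g_k\le9^{j-k}g_j$ for $k\le j$,
\[
|(S_j^\omega)'|\le\frac{82Kg_j}d\Bigl(\frac9d\Bigr)^j
+Kg_j\sum_{l\ge1}\Bigl(\frac9d\Bigr)^l\le\frac{100Kg_j}d.
\]
The atoms of $\mu_{j,i}^\theta$ are the points
$V^{\omega,i}(\theta)=S_j^\omega(\theta^i)+G_jA_j(\theta^i)$. Using $|A_j''|\le K$
and~\eqref{eq-d},
\begin{align}\label{eq-slope}
|d\,(V^{\omega,i})'-G_jA_j'(i/d)|\le101Kg_j/d\le\kappa g_j/8.
\end{align}
Call $i,i'$ \emph{tangent} if $|A_j'(i/d)-A_j'(i'/d)|\le\kappa/2$. In that case
$|A_j'-A_j'(i/d)|\le\kappa$ on $[i'/d,(i'+1)/d)$. By~\eqref{eq-nondeg}, each $i$ is
tangent to at most $d/100$ indices $i'$.

Now expand
\[
Q_{j+1}(r)=\frac1{d^2}\sum_{i,i'}\int_0^1
\langle\mu_{j,i}^\theta,\mu_{j,i'}^\theta\rangle_r\,d\theta.
\]
For tangent pairs, we use
$\langle\mu,\mu'\rangle_r\le\frac12(\|\mu\|_r^2+\|\mu'\|_r^2)$. By~\eqref{eq-avg},
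these pairs contribute at most $Q_j(r)/100$.

Suppose that $i,i'$ are not tangent, and let $D=V^{\omega,i}-V^{\omega',i'}$. Since
$|G_j|=g_j$, it follows from~\eqref{eq-slope} that
\[
\kappa g_j/(4d)\le|D'|\le3Kg_j/d\quad\text{on $[0,1)$.}
\]
Thus $D$ is monotone and $\int_0^1k_r(D)\,d\theta\le4d/(\kappa g_j)$. This integral
vanishes unless $|D|\le r\le g_j$ somewhere. In that case $|D|\le C_2g_j$
everywhere, where $C_2=1+3K/d$. So in all cases
\[
\int_0^1k_r(D)\,d\theta\le\frac{4d}{\kappa g_j}\int_0^11_{\{|D|\le C_2g_j\}}\,d\theta.
\]
Average over $\omega,\omega'$ and apply~\eqref{eq-CS} at scale $g_j$. This gives
\[
\int_0^1\langle\mu_{j,i}^\theta,\mu_{j,i'}^\theta\rangle_r\,d\theta
\le\frac{20C_2d}\kappa\int_0^1\|\mu_{j,i}^\theta\|_{g_j}\|\mu_{j,i'}^\theta\|_{g_j}\,d\theta.
\]
By~\eqref{eq-avg}, the remaining pairs contribute at most
$(20C_2d/\kappa)\,Q_j(g_j)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem-lac}]
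Let $j_1<\dots<j_n=M-2$ be the records, and write $r_l=g_{j_l}$. If $j$ is not a
record, then $g_j=g_{j+1}$. Hence $r_1=g_0$, $\;r_l/9\le r_{l+1}\le r_l$, and
$r_n=1$. Define
\[
q_l=Q_{j_l}(r_l),\qquad \bar q_l=\max\{1/g_0,q_1,\dots,q_l\}.
\]
Since $q_1\le Q_0(g_0)$, we have $\bar q_1=1/g_0$. Apply
Proposition~\ref{prop-rec} at the first $l$ records, and $Q_{j+1}\le Q_j$ at the
other indices. This gives
\[
Q_{j_l+1}(r)\le100^{-l}/r+2C_1\bar q_l\quad\text{for $r\le r_l$.}
\]
If $l<l'\le\min\{2l,n\}$, then $r_{l'}\ge81^{-l}g_0$, and so
\[
q_{l'}\le Q_{j_l+1}(r_{l'})\le1/g_0+2C_1\bar q_l\le(1+2C_1)\bar q_l.
\]
Thus doubling $l$ multiplies $\bar q_l$ by at most $1+2C_1$. Hence
\[
q_n\le(1+2C_1)^{\lceil\log_2n\rceil}/g_0\le M^C/g_0.
\]
By convexity, the law $\mu_W$ of $W$ satisfies
$\|\mu_W\|_1^2\le Q_{M-1}(1)\le Q_{M-2}(1)=q_n$. The same bound holds for
$\tilde W$, and the lemma follows from~\eqref{eq-CS} with $r=1$.
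\end{proof}

\end{document}
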